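\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Filling length and space complexity of the word problem in groups and semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group whose word problem is accepted by a deterministic Turing machine with space function $f(n)$ embeds isometrically in a finitely presented group whose space function (filling length) is equivalent to $f(n)$. Only defining relations are used in derivations, and the word problem need not be decidable. The same holds for monoids. This answers a question of Olshanskii and proves a conjecture of Birget. The construction also characterizes exponential time by isodiametric functions, and it gives a finitely presented group with linear isodiametric function and doubly exponential Dehn function, which answers a question of Stallings.
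\end{abstract}

\section{Introduction}

Let $\la A\mid R\ra$ be a monoid presentation. A {\it derivation} is a sequence of words $w_0\to\dots\to w_t$ in which every step replaces one side of a defining relation by the other. Its {\it space} is $\max |w_i|$. The {\it space function} $s(n)$ is the least number such that any two words of length $\le n$ representing the same element are joined by a derivation of space $\le s(n)$. Counting steps instead gives the Dehn function. For non-decreasing functions we write $f\preceq g$ if $f(n)\le cg(cn)+cn$ for some positive integer $c$ and all $n\ge1$, and $f\sim g$ if $f\preceq g\preceq f$.

We regard a group presentation as a monoid presentation over $A^{\pm1}$ with the relations $aa^{-1}=a^{-1}a=1$ and $r^{\pm1}=1$ for the relators $r$. Up to equivalence, its space function is then Gromov's {\it filling length function} \cite{Gr,GR}.

A deterministic Turing machine (DTM) {\it accepts} a language if it reaches the accept state exactly on the words of that language. On other words it may run forever. Its {\it space function} is the largest number of tape squares, the input included, used on an accepted word of length $\le n$.

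Higman's embedding theorem \cite{H} has refinements that take account of complexity. Nondeterministic time corresponds to the Dehn function of a finitely presented overgroup or oversemigroup \cite{BORS,Bi1}; see \cite{W} for improved bounds. For space, Olshanskii \cite[Theorem 1.1]{O1} proved that a finitely generated semigroup or monoid whose word problem is decided by a DTM of space complexity $f$ embeds in a finitely presented monoid with space function $\sim f$. In \cite{O2} he proved a version for groups in which derivations may also permute words cyclically and break them into pieces. These extra moves can turn an exponential function into a linear one \cite{BR}. He asked whether the theorem and its corollaries hold for groups without them \cite[Remark 1.7]{O1}. Earlier, Birget \cite{Bi2} had conjectured that the word problem of a finitely generated group is in symmetric space $f$ if and only if the group embeds in a finitely presented group with filling length $\preceq f$. We settle both problems.

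\begin{theorem}\label{main}
Let $f$ be the space function of some DTM. Let $S$ be a finitely generated monoid whose word problem is accepted by a DTM with space function $\preceq f$. Then $S$ embeds isometrically in a finitely presented monoid $P$ with space function equivalent to $f$. If $S$ is a group, then $P$ can be chosen to be a group.
\end{theorem}

Here ``isometrically'' means that the generators of $S$ are among those of $P$, and every element of $S$ has the same length in $S$ and in $P$.

\begin{rk}
Theorem \ref{main} contains \cite[Theorem 1.1]{O1}. One adjoins an identity to a semigroup, and observes that the space complexity of a deciding machine is the space function of the machine that accepts whenever the first one halts. No constructibility or superadditivity of $f$ is assumed, and $f$ need not be recursive.
\end{rk}

Reingold's theorem \cite{Re} shows that the hypothesis on $S$ is also necessary. The equivalence of (b) and (c) below, for groups, is Birget's conjecture.

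\begin{cy}\label{crit}
Let $f$ be non-decreasing. For a finitely generated group (monoid) $S$, the following are equivalent:

(a) the word problem of $S$ is accepted by a DTM in space $\preceq f$;

(b) it is accepted in space $\preceq f$ by a symmetric Turing machine in the sense of \cite{LP};

(c) $S$ embeds in a finitely presented group (monoid) with space function $\preceq f$.

In particular, a finitely generated group has word problem in PSPACE if and only if it embeds in a finitely presented group with polynomial filling length.
\end{cy}

\begin{cy}\label{realiz}
Up to equivalence, finitely presented groups, finitely presented monoids and DTMs have the same space functions. For real $\alpha\ge1$, the function $[n^\alpha]$ is equivalent to the filling length function of a finitely presented group if and only if $\alpha$ can be computed with error $O(2^{-m})$ in space $\le 2^{2^m}$.
\end{cy}

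\begin{cy}\label{complete}
Some finitely presented group has linear filling length and PSPACE-complete word problem.
\end{cy}

Our embedding also compares space with diameter. Given a finite group presentation, let $\NN_D$ be the subgroup of the free group generated by the conjugates of the relators by words of length $\le D$. The {\it isodiametric function} assigns to $n$ the least $D$ for which $\NN_D$ contains all words of length $\le n$ that are trivial in the group. It is equivalent to the function measuring diameters of van Kampen diagrams \cite{GR}. The space function is at most exponential in it, and the Dehn function is at most exponential in the space function \cite[Theorem 2.15]{Bi2}. Stallings asked whether the resulting double exponential bound of Cohen and Gersten can be replaced by a single exponential. As Gromov \cite[5C]{Gr} observed, it could if filling length were always bounded by diameter. Both problems are recorded as open in \cite{GR}, and we know of no earlier solution.

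\begin{theorem}\label{gap}
There is a finitely presented group with linear isodiametric function, space function $\sim 2^n$ and Dehn function $\sim 2^{2^n}$.
\end{theorem}

\begin{theorem}\label{exp}
Let $f$ be non-decreasing. A finitely generated group embeds in a finitely presented group with isodiametric function $\preceq f$ if and only if its word problem is accepted by a DTM in time $2^{g(n)}$ for some $g\preceq f$. In particular, polynomial isodiametric functions correspond to EXPTIME.
\end{theorem}

The ``only if'' part of Theorem \ref{exp} is due to Birget \cite{Bi2}.

When a machine is simulated in a group in the usual way, consecutive configurations are conjugate. The history of the computation accumulates as a conjugator, and it may be exponentially longer than the configurations. We avoid histories altogether. Configurations $c$ become free generators $x_c$, and a step $c\to c'$ becomes the element $x_c^{-1}x_{c'}$. Along a computation these elements telescope, so all partial products stay short. Each relator to be imposed is the label of a closed path of configurations, and it is forced by an HNN extension.

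That HNN extension is a form of Higman's rope trick \cite{H}, \cite[IV.7]{LS}. The coding of tapes by integers, and of configurations by conjugates of a letter, comes from Aanderaa and Cohen \cite{AC}. The monoid presentation in Section \ref{mon} is a variant of those in \cite{Mu,Bi1,O1}, and reserving the tape before the computation starts follows \cite{O1,O2}. We make no attempt to keep the Dehn function of $P$ small.

\section{Machines}

\subsection{Machines of constant length}

Fix a finite tape alphabet $T$, a finite set of states $Q$, and endmarkers $\alpha,\omega$. A {\it block} is a word $(\alpha)UqV(\omega)$ with $U,V\in T^*$ and $q\in Q$. The parentheses mean that either marker may be missing. A {\it command} is a replacement of subwords $uqv\to u'q'v'$ such that $|uv|=|u'v'|$, either $u=u'=\alpha$ or $u,u'\in T\cup\{1\}$, and either $v=v'=\omega$ or $v,v'\in T\cup\{1\}$. A finite set of commands makes the set of blocks into a graph. Paths may traverse edges in both directions. Connected blocks have the same length and the same markers.

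\begin{lemma}\label{V}
Let a DTM $M$ accept $\LL\subset\Sigma^*$. There are a finite set of commands $\VV$, distinct states $q_1,q_0$, and a homomorphism $\sigma\colon T^*\to\Sigma^*$ with $|\sigma(t)|\le1$ for $t\in T$, such that

(a) the word $\sigma(UV)$ is the same for connected blocks;

(b) if $\alpha Uq_1\omega$ is connected with $\alpha q_0V\omega$, then $\sigma(U)\in\LL$;

(c) if $M$ accepts $w$ with space $s$, then $\alpha Uq_1\omega$ is connected with $\alpha q_0V\omega$ for some $U,V$ with $\sigma(U)=w$ and $|U|=O(s+1)$.
\end{lemma}

\proof We use a linear bounded automaton with two tracks. The first track holds letters of $\Sigma$ and blanks. It is never changed, and $\sigma$ reads it, skipping blanks. Started at $\alpha Uq_1\omega$, the head moves to $\alpha$ and clears the second track. It then simulates $M$ on the input $\sigma(U)$ on the second track, and stops if it runs out of room. If $M$ accepts, the head returns to $\alpha$ and takes the state $q_0$. This gives (a) and (c).

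The automaton can be chosen so that at most one command applies to any block, and none applies in the state $q_0$. Then the property ``the forward computation reaches $\alpha q_0V\omega$'' is shared by the two ends of every edge. This gives (b). \endproof

\subsection{A machine with labels}\label{labels}

Let $\Sigma=A^{\pm1}$, and let $M$ accept a set $R$ of group words. Take two copies $\VV',\VV''$ of $\VV$ with disjoint sets of states. Add four states $p_1,\dots,p_4$, the {\it sweeping} commands $p_it\to tp_i$ ($t\in T$), and the commands
$$\alpha p_1\to\alpha p_3,\qquad p_1\omega\to q_1'\omega,\qquad \alpha q_0'\to\alpha p_2,$$
$$p_2\omega\to p_4\omega,\qquad p_3\omega\to q_1''\omega,\qquad \alpha q_0''\to\alpha p_4.$$
The {\it label} $\lab(\theta)$ of the command $\theta\colon p_1t\to tp_1$ is $\sigma(t)$. All other commands have empty labels. The label of a path is the product of the labels of its edges, inverted on edges traversed backwards.

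Let $\Phi=F(A)\times\mathbb Z$, where $F(A)$ is the free group. For a block $c=(\alpha)UqV(\omega)$ put $x=\sigma(U)$ and $w=\sigma(UV)$, and let $|x|,|w|$ be their lengths as words. Define $\pos(c)\in\Phi$ by the table
$$\begin{array}{c|cccccc}
q& p_1&\text{in }\VV'&p_2&p_3&\text{in }\VV''&p_4\\ \hline
\pos(c)&(x,0)&(w,0)&(w,|x|)&(1,|x|)&(1,|w|)&(x,|w|)
\end{array}$$
A command $\theta$ multiplies $\pos$ on the right by an element $\inc(\theta)$ that depends only on $\theta$. It equals $(\sigma(t),0)$ for the sweeps of $p_1,p_4$, it equals $(1,|\sigma(t)|)$ for the sweeps of $p_2,p_3$, and it is trivial otherwise.

\begin{lemma}\label{lip}
(a) Let $G$ be a group generated by $A$ in which all words of $R$ are trivial. If a path from $c$ to $c'$ has label $u$, then $|u|_G\le|\pos(c)^{-1}\pos(c')|_\Phi$.

(b) If $M$ accepts $r$ with space $s$, then $r$ is, letter for letter, the label of a closed path whose blocks have both markers and length $O(s+1)$.
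\end{lemma}

\proof (a) The word $w$ is constant along the path. Suppose first that $w\ne1$ in $G$, so that $w\notin R$. By Lemma \ref{V}(b), the path cannot cross $\VV'$ or $\VV''$ from $q_1\omega$ to $\alpha q_0$. Hence it avoids either both states $p_1,p_3$ or both states $p_2,p_4$. In the first case $u=1$. In the second case $u$ is the first coordinate of $\pos(c)^{-1}\pos(c')$.

Now let $w=1$ in $G$. Put $\psi(c)=x$ if the state of $c$ is $p_1$, and $\psi(c)=1$ otherwise. Checking each command, we get $u=\psi(c)^{-1}\psi(c')$ in $G$. The inequality is clear if both blocks, or neither, have state $p_1$. So assume that only $c$ does. Then $\pos(c)=(x,0)$ and $u=x^{-1}$ in $G$. If $\pos(c')$ has first coordinate $1$ or $w$, then the first coordinate of $\pos(c)^{-1}\pos(c')$ equals $x^{-1}$ in $G$. Otherwise its second coordinate is $|w|\ge|x|$.

(b) Take $U,V$ from Lemma \ref{V}(c). Go from $\alpha p_1U\omega$ through $\VV'$ to $\alpha Vp_2\omega$, pass to $\alpha Vp_4\omega$, return through $\VV''$ to $\alpha p_3U\omega$, and close the path. \endproof

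It will be convenient that every command changes the state. So we split each command $\theta\colon uqv\to u'q'v'$ into $uqv\to uq_\theta v$ and $uq_\theta v\to u'q'v'$, where $q_\theta$ is a new state. The second half inherits $\lab$ and $\inc$, the first half has trivial ones, and $\pos$ is defined for $q_\theta$ as it is for $q$. This subdivides the edges and adds isolated blocks, so Lemma \ref{lip} remains true. From now on $Q$ denotes the enlarged set of states.

\subsection{Integer codes}\label{codes}

Put $m=|T|+2$ and identify $T$ with the digits $1,\dots,m-2$. For $k\in\mathbb Z$ and $U=t_1\dots t_j\in T^*$ put
$$k\cdot U=m^jk+t_1m^{j-1}+\dots+t_j.$$
Call an integer a {\it root} if it is congruent to $0$ or $-1$ modulo $m$. Removing the last digit of a non-root decreases its absolute value. Hence every integer is uniquely of the form $k=k_0\cdot U$ with $k_0$ a root. We have $|k_0|\le|k|\le m^{|U|}(|k_0|+1)$, and $|k|\ge m^{|U|-1}$ if $U$ is not empty. Therefore
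\begin{equation}\label{size}
\log(2+|k|)\asymp \log(2+|k_0|)+|U|,
\end{equation}
where $\asymp$ denotes equality up to bounded positive factors.

To a triple $(q,k_0\cdot U,l_0\cdot V)\in Q\times\mathbb Z^2$ with roots $k_0,l_0$ we assign the block $(\alpha)Uq\overleftarrow V(\omega)$. Here $\overleftarrow V$ is $V$ written backwards, $\alpha$ is present iff $k_0=0$, and $\omega$ is present iff $l_0=0$. Applications of a command $uqv\to u'q'v'$ then become the edges
\begin{equation}\label{edge}
(q,\,k\cdot u,\,l\cdot v)\to(q',\,k\cdot u',\,l\cdot v'),\qquad k,l\in\mathbb Z .
\end{equation}
If $u=\alpha$, we allow only $k=0$ and put $0\cdot\alpha=0$, and similarly if $v=\omega$. These edges preserve both roots. So every component of the graph of triples is a copy of a component of the graph of blocks.

\section{Defining relations: monoids}\label{mon}

Let a monoid $S$ be generated by a finite set $A$. Let $M$ accept the language $\{uv'\mid u=_Sv\}$, where $v'$ is the copy of $v$ in a disjoint alphabet $A'$. Take $\VV$ and $\sigma$ from Lemma \ref{V}. Let $\sigma_1(U)$ consist of the $A$-letters of $\sigma(U)$, and let $\sigma_2(U)$ consist of its $A'$-letters with the primes removed. In blocks and commands, we use a copy $T_l$ of $T$ to the left of the state and a disjoint copy $T_r$ to the right.

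The monoid $P_1$ is generated by $A$, $T_l$, $T_r$, the states of $\VV$, and $\alpha,\omega,p,p'$. Its defining relations are the commands of $\VV$ together with
\begin{equation}\label{aux}
\begin{array}{lll}
q_1\omega=p,\quad& t_lp=p\,\sigma_1(t),\quad&\alpha p=1,\\
\alpha q_0=p',& p't_r=\sigma_2(t)\,p',&p'\omega=1\qquad(t\in T).
\end{array}
\end{equation}

\begin{lemma}\label{monoid}
If $M$ has space function $\preceq f$, then so does $P_1$, and $S$ embeds isometrically in $P_1$.
\end{lemma}

\proof If $M$ accepts $uv'$ with space $s$, then Lemma \ref{V}(c) gives a derivation
$$u\to\alpha pu\to\dots\to\alpha Up\to\alpha Uq_1\omega\to\dots\to\alpha q_0V\omega\to p'V\omega\to\dots\to vp'\omega\to v$$
of space $O(s+1)$. So we may add all relations of $S$ to the presentation. It then suffices to show that the embedding is isometric and that equal words of length $\le n$ are joined by a derivation of space $\le n$.

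Let $\approx$ be the congruence generated by the commands and the relations of $S$. The quotient by $\approx$ is a free product $S*P_0$, and no non-empty word is trivial in $P_0$. Call a word {\it clean} if none of its maximal non-empty $A$-subwords is trivial in $S$. Every word can be cleaned by deletions. Two clean words are $\approx$-equivalent iff their corresponding syllables are equal in $S$ or in $P_0$. If both have length $\le n$, they are joined in space $\le n$: we first make the replacements that shorten a syllable.

A {\it reduction} of an $\approx$-class is an application of a relation (\ref{aux}), from left to right, to some representative. The left sides contain no $A$-letters. Hence any reduction of the class of a clean word $W$ can be performed by applying commands to $W$ and then the relation (\ref{aux}). This does not increase the length, and it decreases the number of letters outside $A$. In particular, reduction terminates.

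We claim that any two reductions of a class have a common descendant. Call the states and the letters $p,p'$ {\it heads}. The {\it territory} of a head is the maximal subword around it of the form $(\alpha)UqV(\omega)$, $(\alpha)Up$ or $p'V(\omega)$, with $U\in T_l^*$, $V\in T_r^*$. Distinct territories are disjoint. Commands act inside territories and do not move their ends, and every left side in (\ref{aux}) lies in one territory. The two reductions are performed on words obtained from the same clean word by commands. If they take place in different territories, they commute. If they take place at the same head $p$ or $p'$, they coincide. Three cases remain.

If the territories are $(\alpha)Uq_1\omega$ and $(\alpha)U'q_1\omega$, then both reduce to $(\alpha)p\,\sigma_1(U)$ by Lemma \ref{V}(a). The case of two occurrences of $\alpha q_0$ is symmetric. Finally, if one territory contains $q_1\omega$ and the other contains $\alpha q_0$, then they are $\alpha Uq_1\omega$ and $\alpha q_0V\omega$. They reduce to $\sigma_1(U)$ and $\sigma_2(V)$, which are equal in $S$ by Lemma \ref{V}(a),(b). This proves the claim.

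By Newman's lemma, every class has a unique irreducible descendant, and two words are equal in $P_1$ iff these descendants coincide. We have seen that a word is brought to its irreducible descendant without increasing its length. This gives the bound on space. Classes of words over $A$ are irreducible and consist of words over $A$, so $S$ embeds isometrically. \endproof

\section{Defining relations: groups}

\subsection{Two kinds of extensions}

We call a group presentation, finite or not, {\it linear} if its space function is $O(n)$. It is enough to check this for derivations of trivial words to the empty word. For a group element, $|\cdot|$ denotes length in the given generators. We write $[x,y]=x^{-1}y^{-1}xy$.

Let a family of words $Y$ generate a subgroup $L$ of a finitely generated group $\Gamma$. We call $L$ {\it tame} with respect to $Y$ if there is $C$ with the following property. Every $\ell\in L$ is a product $y_1^{\pm1}\dots y_N^{\pm1}$, $y_i\in Y$, in which the words $y_i$ and the elements $y_1^{\pm1}\dots y_i^{\pm1}$ have length $\le C|\ell|$. No bound on $N$ is required. For finite $Y$, tameness does not depend on $Y$.

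\begin{lemma}\label{cent}
Let $\Gamma$ and $\Delta$ have finite linear presentations, and let $K\le\Gamma$ be finitely generated and tame. Then the natural finite presentation of $\la\Gamma,\Delta\mid[K,\Delta]=1\ra$ is linear.
\end{lemma}

\proof Let a word $W$ of length $\le n$ represent an element of $K$. Let $W_i$ be geodesic words for the partial products given by tameness, and let $d$ be a generator of $\Delta$. We can pass from $W_{i+1}dW_{i+1}^{-1}$ to $W_iy^{\pm1}dy^{\mp1}W_i^{-1}$, and then to $W_idW_i^{-1}$, in space $O(n)$. Hence $d$ can be moved across $W$ in space $O(n)$.

By the normal form theorem for $\Gamma*_K(K\times\Delta)$, a trivial word involving $\Delta$ has either a trivial $\Delta$-syllable or two $\Delta$-syllables separated by a word representing an element of $K$. So we can decrease the number of $\Delta$-syllables, in space $O(n)$, and obtain a word that is no longer than before. We end with a trivial word of $\Gamma$. \endproof

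The group $\Gamma$ is a retract of this extension, so its tame subgroups remain tame. Thus the lemma can be applied successively to several subgroups of $\Gamma$.

\begin{lemma}\label{rope}
Let $\Gamma$ have a finite linear presentation, and let $L\le\Gamma$ be tame with respect to $Y$. Let $G$ be generated by a finite set $A$, and let $\pi\colon L\to G$ be a homomorphism with $|\pi(\ell)|_G\le|\ell|_\Gamma$. For $y\in Y$, let $g_y$ be a word representing $\pi(y)$ and no longer than $y$. Add to the presentation of $\Gamma$ the generators $A$ and $\tau$, all words trivial in $G$, the commutators of $A$ with the generators of $\Gamma$, and the relations
$$[y,\tau]=g_y\qquad(y\in Y).$$
The resulting presentation is linear, and $G$ embeds isometrically in the group it defines.
\end{lemma}

\proof The group is the HNN extension of $\Gamma\times G$ with $\tau^{-1}\ell\tau=\ell\pi(\ell)$ for $\ell\in L$. Let a word $W$ of length $\le n$ represent $\ell\in L$. Let $\ell_0=1,\dots,\ell_N=\ell$ be the partial products given by tameness. Choose words $W_i$ for $\ell_i$ and $V_i$ for $\pi(\ell_i)$ of length $O(n)$, where $W_0,V_0$ are empty, $W_N=W$, and $|V_N|\le|W|$. Put
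\begin{equation}\label{Z}
Z_i=W_i\,\tau\,W_i^{-1}V_i^{-1}.
\end{equation}
Let $\ell_{i+1}=\ell_iy^\varepsilon$. Replace $W_{i+1}$ by $W_iy^\varepsilon$ and $V_{i+1}$ by $V_ig_y^\varepsilon$, and then replace $y^\varepsilon\tau y^{-\varepsilon}g_y^{-\varepsilon}$ by $\tau$, using commutation. This transforms $Z_{i+1}$ into $Z_i$ in space $O(n)$. So $Z_N$ is joined to $\tau$ in space $O(n)$, and hence $\tau^{-1}W\tau$ is joined to $WV_N$.

Now take a word of length $n$ representing an element of $G$. While it contains $\tau^{\pm1}$, Britton's lemma gives a pinch. After sorting the letters inside it, the pinch is $\tau^{-1}WV\tau$ with $V=1$ in $G$, or $\tau WV\tau^{-1}$ with $V=\pi(W)$ in $G$. We replace it by $WV_N$ or by $W$, respectively. The $\Gamma$-letters are kept, and the $A$-letters inside the pinch are replaced by at most $|W|$ new ones. By induction, the number of $A$-letters in each maximal $\tau$-free subword is at most the length of the part of the original word from which it arose. So all these words have length $\le2n$, and every step takes space $O(n)$.

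We end with a word of $\Gamma\times G$ having at most $n$ letters from $A^{\pm1}$. This proves that $G$ embeds isometrically. If the original word is trivial, we finish by deleting the $A$-part and using the linearity of $\Gamma$. \endproof

\begin{rk}\label{central}
Let $\pi\colon L\to G$ be any homomorphism and let $\zeta$ be central in $G$. Then $(\ell,\zeta^k)\mapsto(\ell,\pi(\ell)\zeta^k)$ is an isomorphism between subgroups of $\Gamma\times G$. So $G$ still embeds if we add the relation $[\zeta,\tau]=1$, which makes $\zeta$ central in the whole group.
\end{rk}

\subsection{The graph of configurations}

Until the end of this section, $M$ accepts a set $R$ of group words over $A$, and we use the machine of Subsections \ref{labels} and \ref{codes}. We denote by $G$ any group generated by $A$ in which the words of $R$ are trivial.

Let $B=\la b,d\mid dbd^{-1}=b^2\ra$. It is well known that $|b^k|_B\asymp\log(1+|k|)$. The group $B$ is asynchronously combable \cite[7.4]{Ep}, so its presentation is linear by a theorem of Gersten (see \cite[Section 2]{GR}). Hence the direct product
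$$\Lambda=\Phi\times\prod_{q\in Q}(B\times B)_q$$
has a finite linear presentation. It acts on $X=Q\times\Phi\times(B\times B)$: on the points with state $q$ it acts by left multiplication through the factor $\Phi\times(B\times B)_q$. Put $o_q=(q,1,1)$. For $c=(q,\varphi,\beta)$ and $c'=(q',\varphi',\beta')$ put
$$\|c\|=|\varphi|+|\beta|,\qquad \dist(c,c')=|\varphi^{-1}\varphi'|.$$
Thus $\|c\|$ is the least length of an element $\lambda$ with $c=\lambda o_q$, and $\dist$ is $\Lambda$-invariant.

We define a graph $\GG$ with vertex set $X$. For each edge $(q,k,l)\to(q',k',l')$ of the graph of triples, given by a command $\theta$, and for each $\varphi\in\Phi$, it has a {\it $\theta$-edge}
$$(q,\varphi,(b^k,b^l))\to(q',\varphi\inc(\theta),(b^{k'},b^{l'}))$$
with label $\lab(\theta)$. There are no other edges.

\begin{lemma}\label{graph}
(a) If $c$ and $c'$ are connected in $\GG$, then $\|c'\|=O(\|c\|+1)$.

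(b) There is a map $\psi\colon X\to G$ such that every path from $c$ to $c'$ has label $\psi(c)^{-1}\psi(c')$ in $G$. For connected $c,c'$ we have $|\psi(c)^{-1}\psi(c')|_G\le\dist(c,c')$.

(c) If $M$ accepts $r$ with space $s$, then $r$ is the label of a closed path whose vertices have size $\|c\|=O(s+1)$.

(d) Distinct $\theta$-edges have no common vertices. They form one orbit of a finitely generated tame subgroup $K_\theta\le\Lambda$. The $\theta$-edge starting at $c$ is the translate of a fixed one by some $\kappa\in K_\theta$ with $|\kappa|=O(\|c\|+1)$.
\end{lemma}

\proof Along a path, the two roots and the length of the block do not change. The $\Phi$-coordinate is multiplied by the same increments as $\pos$, and $|\pos|$ is at most twice the length of the block. With (\ref{size}), this gives (a). By Lemma \ref{lip}(a), the label of a path from $c$ to $c'$ has length $\le\dist(c,c')$ in $G$. In particular, closed paths have trivial labels in $G$, and (b) follows. Part (c) follows from Lemma \ref{lip}(b) and (\ref{size}), with both roots equal to $0$.

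For (d), let $\theta$ be $uqv\to u'q'v'$, and recall that $q\ne q'$. The $\theta$-edges are parametrized by $\varphi$ and by $k,l$ from (\ref{edge}). Either end of an edge determines these parameters, and the two ends have different states. So the edges are disjoint. Let $\kappa_1\in\Lambda$ have the entries $b^{m^{|u|}}$ and $b^{m^{|u'|}}$ in the first factors of $(B\times B)_q$ and $(B\times B)_{q'}$, and trivial entries elsewhere. Define $\kappa_2$ in the same way from $v,v'$ and the second factors. Let $K_\theta$ be generated by $\Phi,\kappa_1,\kappa_2$, where $\kappa_1$ is omitted if $u=\alpha$, and $\kappa_2$ is omitted if $v=\omega$. The element $\varphi\kappa_1^k\kappa_2^l$ takes the edge with parameters $(1,0,0)$ to the edge with parameters $(\varphi,k,l)$, and
$$|\varphi\kappa_1^k\kappa_2^l|\asymp|\varphi|+\log(1+|k|)+\log(1+|l|).$$
This gives the bound on $|\kappa|$. It also gives tameness: we follow a geodesic to $\varphi$ and then change the two exponents monotonically. \endproof

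\subsection{The group $\Gamma$ and its subgroup $L$}

Let $F(X)$ be the free group with basis $\{x_c\mid c\in X\}$, and let $E=F(X)\rtimes\Lambda$, where $\lambda x_c\lambda^{-1}=x_{\lambda c}$. The group $E$ is obtained from $\Lambda$ by adding, for each $q$, a generator $x_{o_q}$ commuting with the stabilizer of $o_q$. These stabilizers are direct factors of $\Lambda$, and so they are tame. By Lemma \ref{cent}, $E$ has a finite linear presentation.

\begin{lemma}\label{E}
Let $e=x_{c_1}^{\pm1}\dots x_{c_N}^{\pm1}\lambda$, where $\lambda\in\Lambda$ and the product is reduced in $F(X)$. Put $n=|e|_E$. Then $|\lambda|\le n$, $\|c_i\|\le n$, every prefix $x_{c_1}^{\pm1}\dots x_{c_i}^{\pm1}$ has length $\le2n$ in $E$, and $\sum_{i<N}\dist(c_i,c_{i+1})\le n$.
\end{lemma}

\proof Take a shortest word for $e$, with $\Lambda$-subwords $\lambda_0,\lambda_1,\dots$ separated by single letters $x_{o_q}^{\pm1}$. Move the $\lambda_i$ to the right. The $i$-th letter $x_{o_q}^{\pm1}$ becomes $x_c^{\pm1}$ with $c=\lambda_0\dots\lambda_{i-1}o_q$. The product obtained is reduced, since otherwise two letters could be deleted from the word. So it is the given product. All the estimates follow; for the last one, note that $\dist(c_i,c_{i+1})\le|\lambda_i|$. \endproof

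To an edge $c\to c'$ of $\GG$ we assign the element $x_c^{-1}x_{c'}$. Let $J\le F(X)$ be generated by all these elements, and let $J_\theta$ be generated by those coming from $\theta$-edges. Let $z_\theta$ correspond to the fixed $\theta$-edge of Lemma \ref{graph}(d). Then
$$L_\theta=\la z_\theta,K_\theta\ra=J_\theta\rtimes K_\theta,\qquad J\cap L_\theta=J_\theta .$$
A cancellation between two adjacent factors of the form $x_c^{-1}x_{c'}$ merges them into one factor of the same form. Therefore:

\medskip
\noindent$(*)$ {\it The reduced form of an element of $J$ is a product of factors $x_c^{-1}x_{c'}$ with $c,c'$ connected in $\GG$. For an element of $J_\theta$, the vertices $c,c'$ are the ends of a $\theta$-edge.}

\begin{lemma}\label{Ltheta}
The subgroup $L_\theta$ is tame in $E$.
\end{lemma}

\proof Let $e\in L_\theta$ have length $n\ge1$. By $(*)$ and Lemmas \ref{E} and \ref{graph}(d), $e$ is a product of factors $\kappa z_\theta^{\pm1}\kappa^{-1}$ followed by one element of $K_\theta$. The partial products, and all the elements of $K_\theta$ involved, have length $O(n)$. Now use the tameness of $K_\theta$. \endproof

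For every command $\theta$ take a copy $\Lambda_\theta$ of $\Lambda$, and put
$$\Gamma=\la E,\ \Lambda_\theta\mid [L_\theta,\Lambda_\theta]=1\ \text{ for all }\theta\ra .$$
By Lemmas \ref{cent} and \ref{Ltheta}, $\Gamma$ has a finite linear presentation. It is the tree product of $E$ and the groups $L_\theta\times\Lambda_\theta$, amalgamated over the $L_\theta$. Call an expression
\begin{equation}\label{nf}
e_0\mu_1e_1\dots\mu_Ne_N,\qquad e_i\in E,\quad 1\ne\mu_i\in\Lambda_{\theta_i},
\end{equation}
{\it reduced} if $e_i\notin L_{\theta_i}$ whenever $\theta_i=\theta_{i+1}$. By the normal form theorem \cite[I.5.2]{Se}, two reduced expressions for the same element have the same $N$, $\theta_i$ and $\mu_i$. Moreover, their prefixes ending with $\mu_i$ lie in the same left coset of $L_{\theta_i}$.

For $\kappa\in K_\theta$, let $\tilde\kappa$ be the product of $\kappa$ and its copy in $\Lambda_\theta$. The map $\kappa\mapsto\tilde\kappa$ is an isomorphism onto a subgroup $\tilde K_\theta$, and $\tilde\kappa$ acts on $J_\theta$ by conjugation exactly as $\kappa$ does. Let the finite family $Y$ consist of words for the elements $z_\theta$ and for generators of the groups $\tilde K_\theta$. Put $g_y=\lab(\theta)$ for $y=z_\theta$, and let $g_y$ be empty for the other $y$. The subgroup $L=\la Y\ra$ is generated by $J$ and the $\tilde K_\theta$.

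The element assigned to a $\theta$-edge is $\tilde\kappa z_\theta\tilde\kappa^{-1}$, with $\kappa$ as in Lemma \ref{graph}(d). The product of such elements along a path telescopes. Since $K_\theta$ is tame, we obtain:

\medskip
\noindent$(**)$ {\it Let a path from $c$ to $c'$ in $\GG$ have all vertices of size $\le n$. Then $x_c^{-1}x_{c'}$ is a product of elements $y^{\pm1}$, $y\in Y$, with partial products of length $O(n+1)$, such that the corresponding words $g_y^{\pm1}$ spell the label of the path.}

\begin{lemma}\label{L}
(a) There is a homomorphism $\pi\colon L\to G$ with $\pi(y)=g_y$ for $y\in Y$.

(b) $|\pi(\ell)|_G\le|\ell|_\Gamma$ for all $\ell\in L$.

(c) $L$ is tame in $\Gamma$.
\end{lemma}

\proof (a) Consider the tree product of $J$ and the groups $J_\theta\rtimes\tilde K_\theta$, amalgamated over the $J_\theta$. It maps onto $L$. Each of its elements can be written as
\begin{equation}\label{nfL}
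j_0\tilde\kappa_1j_1\dots\tilde\kappa_Nj_N,\qquad j_i\in J,\quad 1\ne\kappa_i\in K_{\theta_i},
\end{equation}
with $j_i\notin J_{\theta_i}$ whenever $\theta_i=\theta_{i+1}$. Since $J\cap L_\theta=J_\theta$, the image of (\ref{nfL}) in $\Gamma$ is a reduced expression, whose $E$-factors are $j_0\kappa_1,\dots,j_{N-1}\kappa_N,j_N$. So this tree product is isomorphic to $L$.

Define $\pi$ on $J$ as the restriction of the homomorphism $x_c\mapsto\psi(c)$. It sends the element of every $\theta$-edge to $\lab(\theta)$. Hence its restriction to $J_\theta$ is invariant under conjugation by $\tilde K_\theta$, and we can extend $\pi$ to $L$ by $\pi(\tilde K_\theta)=1$.

(b) Let $|\ell|=n\ge1$. Among the shortest words for $\ell$, choose one with the fewest syllables from the groups $\Lambda_\theta$. It gives a reduced expression (\ref{nf}), because an element $e_i\in L_{\theta_i}$ could be interchanged with $\mu_i$. We have $\sum|e_i|+\sum|\mu_i|\le n$. Compare it with an expression (\ref{nfL}) for $\ell$. Then $\mu_i$ is the copy of $\kappa_i$, and the prefixes
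$$h_i=e_0\mu_1\dots e_{i-1}\mu_i,\qquad \ell_i=j_0\tilde\kappa_1\dots j_{i-1}\tilde\kappa_i$$
satisfy $h_i\in\ell_iJ_{\theta_i}K_{\theta_i}$. Since $\tilde\kappa_i$ normalizes $J_{\theta_i}$, we can move any element of $J_{\theta_i}$ out of $j_i$ and across $\tilde\kappa_i$. This multiplies $\ell_i$ on the right by that element and leaves the other prefixes unchanged. So we may assume that $h_i=\ell_i\lambda_i$ with $\lambda_i\in K_{\theta_i}$. Put $\lambda_0=\lambda_{N+1}=\kappa_{N+1}=1$. As $\lambda_{i+1}$ commutes with $\mu_{i+1}$, we get
\begin{equation}\label{key}
\lambda_ie_i=j_i\kappa_{i+1}\lambda_{i+1}\qquad(0\le i\le N).
\end{equation}
Thus the $F(X)$-component of $e_i$ is the translate $\lambda_i^{-1}j_i\lambda_i$. By Lemma \ref{E} and the invariance of $\dist$, the distances between consecutive letters in the reduced form of $j_i$ have sum at most $|e_i|$. By $(*)$ and Lemma \ref{graph}(b), $|\pi(j_i)|_G\le|e_i|$. Summing over $i$ gives $|\pi(\ell)|_G\le n$.

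(c) Projecting (\ref{key}) to $\Lambda$ gives $|\lambda_{i+1}|\le|\lambda_i|+|e_i|+|\mu_{i+1}|$ for $i<N$. Hence $|\lambda_i|\le n$ and $|\ell_i|\le2n$. Also $|\kappa_i|\le n$, and so $|j_i|_E\le4n$ by (\ref{key}). It remains to write each $\tilde\kappa_i$ and each $j_i$ as a product of elements of $Y^{\pm1}$ with partial products of length $O(n)$. For $\tilde\kappa_i$ this is the tameness of $K_{\theta_i}$. By $(*)$ and Lemma \ref{E}, $j_i$ is a product of factors $x_c^{-1}x_{c'}$, with $c,c'$ connected and of size $O(n)$, whose partial products have length $O(n)$. By Lemma \ref{graph}(a), a path from $c$ to $c'$ has all its vertices of size $O(n)$. Now apply $(**)$. \endproof

\subsection{The embedding}

Let $H(R)$ be the finite presentation obtained from that of $\Gamma$ by adding the generators $A$ and $\tau$, the commutators of $A$ with the generators of $\Gamma$, and the relations $[y,\tau]=g_y$ for $y\in Y$. It depends on $M$ but not on $G$. Let $H(R,G)$ be obtained from it by adding, as relators, all words over $A^{\pm1}$ that are trivial in $G$.

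\begin{lemma}\label{H}
(a) If $M$ accepts $r$ with space $s$, then $r$ is joined to the empty word over $H(R)$ in space $O(s+1)$.

(b) The presentation $H(R,G)$ is linear, and $G$ embeds isometrically in the group it defines.

(c) If $\zeta$ is central in $G$, then $G$ embeds in a quotient of $H(R,G)$ in which $\zeta$ is central.
\end{lemma}

\proof Parts (b) and (c) follow from Lemmas \ref{rope} and \ref{L} and Remark \ref{central}. For (a), apply $(**)$ to the closed path of Lemma \ref{graph}(c). We get elements $\ell_0=1,\ell_1,\dots,\ell_N=1$ of length $O(s+1)$. Form the words (\ref{Z}), taking geodesic words $W_i$ and taking for $V_i$ the part of $r$ spelled in the first $i$ steps. Now $V_{i+1}$ coincides with $V_ig_y^\varepsilon$ letter for letter, so the passage from $Z_{i+1}$ to $Z_i$ uses no relation of $G$. Hence $Z_N=\tau r^{-1}$ is joined to $Z_0=\tau$ over $H(R)$ in space $O(s+1)$. \endproof

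\section{Lower bounds and completion of proofs}

\subsection{Lower bounds for space}

Reingold's theorem \cite{Re} states that connectivity of two vertices in an undirected graph with $N$ vertices can be decided deterministically in work space $O(\log N)$.

\begin{lemma}\label{rein}
The word problem of a finitely presented monoid is accepted by a DTM whose space function is equivalent to that of the monoid.
\end{lemma}

\proof Given words $u,v$, try successively $s=\max(|u|,|v|),\ \max(|u|,|v|)+1,\dots$. Mark $s$ squares and test whether $u$ and $v$ are joined by a derivation of space $\le s$. Accept if they are. The graph in question is undirected, has $2^{O(s)}$ vertices, and its adjacency relation is computable in space $O(s)$. So the test takes space $O(s)$. \endproof

The next lemma is a diagonal argument in the manner of Blum's compression theorem \cite{Bl}.

\begin{lemma}\label{diag}
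Let $f$ be the space function of a DTM $M_0$. There is a language $\LL\subset\{\beta_0,\beta_1\}^*$ that is accepted by a DTM with space function $\preceq f$, and such that every DTM accepting it has space function $\succeq f$.
\end{lemma}

\proof We may assume that $M_0$ has input alphabet $\{\beta_0,\beta_1\}$. Enumerate the DTMs with this input alphabet as $M_1,M_2,\dots$. Take a universal machine $\mathcal U$ that accepts $(e,v)$ iff $M_e$ accepts $v$, and then uses at most $c_e(s+1)$ squares, where $s$ is the space used by $M_e$. Let $\LL$ consist of the words $v=\beta_0^e\beta_1x$, $e\ge1$, such that $M_0$ accepts $x$, say with space $s(x)$, and $\mathcal U$ does not accept $(e,v)$ within $s(x)$ squares. Using a step counter, we can check the last condition in space $O(s(x)+|v|)$. So $\LL$ is accepted in space $\preceq f$.

Suppose that $M_e$ accepts $\LL$ and has space function $g$. Let $M_0$ accept $x$, and put $v=\beta_0^e\beta_1x$. If $v\notin\LL$, then $\mathcal U$ accepts $(e,v)$, and so $M_e$ accepts $v$, a contradiction. Thus $v\in\LL$. Hence $\mathcal U$ accepts $(e,v)$, but uses more than $s(x)$ squares. Therefore $s(x)<c_e(g(|x|+e+1)+1)$, and $f\preceq g$. \endproof

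Let $F$ be the free group on $\beta_0,\beta_1,\gamma$, and let $\LL\subset\{\beta_0,\beta_1\}^*$. The words $v\gamma v^{-1}$, $v\in\LL$, freely generate a subgroup of $F$. As in Lemma \ref{E}, an element of length $n$ in this subgroup is a product of at most $n$ of these generators and their inverses, with $|v|\le n$ and with partial products of length $\le2n$. So the subgroup is tame.

Let $G_0$ be a finitely generated group, and let a function $\val$ assign to each $v\in\LL$ a generator of $G_0$ or $1$. Lemma \ref{rope} gives an HNN extension of $F\times G_0$ with a stable letter $\delta$ and a linear presentation containing the relations
\begin{equation}\label{yv}
y_v=\val(v)\quad(v\in\LL),\qquad\text{where }y_v=[v\gamma v^{-1},\delta].
\end{equation}
For trivial $G_0$, we denote this group by $G(\LL)$. By Britton's lemma, $y_v=1$ in $G(\LL)$ iff $v\in\LL$.

\begin{lemma}\label{Hf}
For every space function $f$ of a DTM, there is a finitely presented group $H_f$ with space function $\preceq f$ such that every finitely presented monoid containing $H_f$ has space function $\succeq f$.
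\end{lemma}

\proof Take $\LL$ from Lemma \ref{diag}. The set $R=\{y_v\mid v\in\LL\}$ is accepted in space $\preceq f$. Put $H_f=H(R)$. The presentations $H(R,G(\LL))$ and $\la\beta_0,\beta_1,\gamma,\delta\mid R\ra$ are linear. So a trivial word of length $n$ has a derivation to $1$ of space $O(n)$ that uses the relators of $H(R)$ and words of $R$ of length $O(n)$. By Lemma \ref{H}(a), $H_f$ has space function $\preceq f$ and contains $G(\LL)$.

If a finitely presented monoid with space function $g$ contains $H_f$, then by Lemma \ref{rein} the language $\LL=\{v\mid y_v=1\}$ is accepted in space $\preceq g$. Hence $g\succeq f$. \endproof

\noindent{\bf Proof of Theorem \ref{main}.} For a monoid $S$, take $P_1$ from Lemma \ref{monoid}. For a group $S$, let $R$ be the set of all words trivial in $S$, and put $P_1=H(R)$. By Lemma \ref{H}(a), the presentations $H(R)$ and $H(R,S)$ define the same group. By Lemma \ref{H}(b), it contains $S$ isometrically, and equal words of length $\le n$ are joined over $H(R,S)$ in space $O(n)$. Each word of $R$ used in this derivation has length $O(n)$. Replacing its insertion or deletion by the derivation from Lemma \ref{H}(a), we see that $P_1$ has space function $\preceq f$.

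In both cases put $P=P_1\times H_f$. It contains $S$ isometrically. Its space function is $\preceq f$, since we can sort the letters of a word and then treat the two factors in turn. It is $\succeq f$ by Lemma \ref{Hf}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{crit}.} Theorem \ref{main}, applied to the space function of the given machine, shows that (a) implies (c). Lemma \ref{rein} gives the converse. A DTM is simulated by a symmetric machine in the same space \cite{LP}. Conversely, the configuration graph of a symmetric machine is undirected, so the argument of Lemma \ref{rein} shows that (b) implies (a). \qed

\medskip
\noindent{\bf Proof of Corollary \ref{realiz}.} The first statement follows from Lemmas \ref{rein} and \ref{Hf}. The second then follows from the same criterion for monoids \cite[Corollary 1.6]{O1}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{complete}.} Let $\LL$ be the set of true quantified Boolean formulas, written in binary. It is PSPACE-complete and decidable in linear space. As in Lemma \ref{Hf}, the group $H(\{y_v\mid v\in\LL\})$ has linear space function and contains $G(\LL)$. Its word problem is PSPACE-hard, and it is in PSPACE by Lemma \ref{rein}. \qed

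\subsection{Diameters}

We use two properties of the subgroups $\NN_D$ defined in the Introduction. First, they are subgroups, so multiplying any number of their elements costs nothing. Second, if a word has a derivation to $1$ of space $n$ using relators that lie in $\NN_D$, then the word lies in $\NN_{D+n}$. In particular, if $R$ is accepted in linear space, then by Lemma \ref{H}(a) every $r\in R$ lies in the subgroup $\NN_{O(|r|+1)}$ of the presentation $H(R)$.

\medskip
\noindent{\bf Proof of Theorem \ref{gap}.} Let $A=\{\beta_0,\beta_1,\gamma,\delta,\zeta\}$. For each $n\ge0$, list the words of length $n$ in $\beta_0,\beta_1$ lexicographically as $v_0,\dots,v_{2^n-1}$. Let $R$ consist of the words
$$y_{v_0}\zeta^{-1},\qquad y_{v_{i+1}}y_{v_i}^{-2}\quad(0\le i<2^n-1)$$
for all $n$. This set is decidable in linear space. Let $H$ be $H(R)$ with the additional relator $\zeta$.

All the words of $R$ belonging to a given $n$ lie in one subgroup $\NN_D$ of the presentation $H$, with $D=O(n+1)$. By induction on $i$, so do all the $y_{v_i}$. The words of $R$ are trivial in $G=G(\{\beta_0,\beta_1\}^*)$ if we put $\zeta=1$. By Lemma \ref{H}(b) and the linearity of the presentation (\ref{yv}), a word of length $n$ that is trivial in $H$ has a derivation to $1$ of space $O(n)$ using relators of $H$ and words $y_v$. So it lies in $\NN_{O(n)}$, and the isodiametric function of $H$ is linear. By \cite[Theorem 2.15]{Bi2}, the space function is $\preceq2^n$ and the Dehn function is $\preceq2^{2^n}$.

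For the lower bound we use a central extension, as in \cite{BMS}. By Remark \ref{central}, there is a group $\hat G$ generated by $A$ in which $\zeta$ is central of infinite order and $y_{v_i}=\zeta^{2^i}$ for all $n$ and $i$. The words of $R$ are trivial in $\hat G$. By Lemma \ref{H}(c), $\hat G$ embeds in a group in which $\zeta$ is central and all relators of $H$ other than $\zeta$ are trivial. Hence any derivation from $y_{v_i}$ to $1$ over $H$ uses the relator $\zeta$ at least $2^i$ times. For $i=2^n-1$ we get a word of length $4n+4$ that needs at least $2^{2^n-1}$ steps. So the Dehn function is $\succeq2^{2^n}$. A derivation of space $s$ without repeated words has $2^{O(s)}$ steps, so the space function is $\succeq2^n$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{exp}.} Membership of a word of length $n$ in $\NN_D$ is decided by Stallings foldings in time $2^{O(D+n)}$. Trying $D=1,2,\dots$ proves the ``only if'' part, as in \cite{Bi2}.

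Conversely, let a DTM $M$ accept the word problem of $G=\la A\ra$ in time $2^{g(n)}$. After multiplying $g$ by a constant, we may assume that $M$ has one tape and that, on accepting, it stays forever at the leftmost square. Let $\Omega$ be a finite non-abelian simple group large enough to encode the contents of a square together with the state of the head. Fix $h\in\Omega\setminus\{1\}$. Every function $\Omega^3\to\Omega$ is given by a word with constants from $\Omega$ \cite{MR}. We use this to evaluate circuits, as Barrington \cite{Ba} did.

{\bf Step 1: circuits.} For a word $w$ and $k\ge1$, the table of the first $2^k$ steps of $M$ on $w$ is a circuit with values in $\Omega$. Each gate $v$ has a value
$$\val(v)=\Pi_v(\val(v'),\val(v''),\val(v''')),$$
where $v',v'',v'''$ are earlier gates and $\Pi_v$ is taken from a fixed finite set of words with constants. For the initial and boundary gates, $\Pi_v$ is a constant. We add an output gate $o(w,k)$, whose value is $h$ if $M$ accepts $w$ within $2^k$ steps and is $1$ otherwise. We name each gate by a word in $\beta_0,\beta_1$ that records $w$, $k$, and the time and position in binary. We choose these names of length $\asymp|w|+k$, so that $\Pi_v,v',v'',v'''$ are computable from $v$ in linear space. For a word $v$ that names no gate, put $\val(v)=\Pi_v=1$.

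{\bf Step 2: the group.} Apply Lemma \ref{rope} to $\Gamma=L=F(\bar A)$, where $\bar A$ is a copy of $A$, and $\pi(\bar a)=a$. We get a group $G_1\ge G$ with a stable letter $\tau_1$ such that $[\bar w,\tau_1]=w$ for all words $w$. Let $G_2$ be the regular wreath product $G_1\wr\Omega$, generated by the generators of one coordinate copy of $G_1$ and the non-trivial elements of $\Omega$. It is presented by the relations of $G$ and finitely many others, which include the multiplication table of $\Omega$. This presentation is linear: we write a word as a product of $\Omega$-conjugates of generators of $G_1$ and one element of $\Omega$, sort by coordinates, and use the linearity of $G_1$. The finitely many additional relations transform $[[h,\bar w],\tau_1]$ into $[\bar w,\tau_1]$, and then into $w$, in space $O(|w|+1)$.

Let $G_3$ be the extension (\ref{yv}) with $G_0=G_2$ and $\LL=\{\beta_0,\beta_1\}^*$. It contains $G$. It has a linear presentation consisting of a finite set $R_0$, the relators of $G$, and the words $y_v\val(v)^{-1}$. Let $R$ consist of $R_0$ and all the words
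$$y_v\,\Pi_v(y_{v'},y_{v''},y_{v'''})^{-1},\qquad [[y_{o(w,k)},\bar w],\tau_1].$$
These words are trivial in $G_3$, and $R$ is decidable in linear space. We show that $H(R)$ is the required group.

{\bf Step 3: the estimate.} Fix $(w,k)$. Let $\NN$ be the subgroup of the free group generated by the relators of the multiplication table of $\Omega$, the words of $R$ of the first kind for the gates of this circuit, and the conjugates of all these by single letters of $\Omega$. Then $\NN\le\NN_{O(|w|+k)}$. Since $\NN$ contains the multiplication table, it is normalized by the letters of $\Omega$. By induction along the circuit, $y_v\in\NN\val(v)$ for each of its gates. If $v$ names no gate, then $y_v\in R$. Thus
$$y_v\val(v)^{-1}\in\NN_{O(|v|+1)}\quad\text{for every }v.$$

Now let $w$ be trivial in $G$, with $|w|\le n$, and put $k=\lceil g(n)\rceil+1$. Then $\val(o(w,k))=h$. Replace the four occurrences of $y_{o(w,k)}^{\pm1}$ in $[[y_{o(w,k)},\bar w],\tau_1]$ by $h^{\pm1}$. We find that $[[h,\bar w],\tau_1]$ lies in $\NN_{O(n+k)}$, and by Step 2 so does $w$.

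Thus all relations of $G_3$ hold in $H(R)$, and $G$ embeds in $H(R)$ by Lemma \ref{H}(b). By the same lemma and Step 2, a trivial word of length $n$ has a derivation to $1$ of space $O(n)$ using relators of $H(R)$ and of the above presentation of $G_3$. Each relator used has length $O(n)$, and so it lies in $\NN_D$ with $D=O(n+g(Cn))$ for a constant $C$. Hence the isodiametric function of $H(R)$ is $\preceq g$. \qed

\end{document}
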